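# Poisson entropy dominates Krengel entropy: an Abramov formula with scattered blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conservative transformation $T$ of a $\sigma$-finite measure space has a Krengel entropy, defined by inducing on sets of finite measure, and a Poisson entropy, defined by its Poisson suspension. Janvresse and de la Rue showed that the two may differ. They asked whether Poisson entropy always dominates Krengel entropy, or at least whether zero Poisson entropy forces zero Krengel entropy. We prove the inequality for every conservative automorphism.

The proof gives a formula resembling an Abramov-type principle known for intermittent sources: the information in a word is the number of its blocks times the entropy of one block. We show that such a product computes the Poisson entropy exactly, provided blocks may be scattered and interleaved. The tools are random colourings, the polynomial Freiman–Ruzsa theorem, and a count of regions in hyperplane arrangements.

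## 1. Introduction

*Entropies in infinite measure.* Kolmogorov entropy has several extensions to a conservative transformation $T$ preserving an infinite measure $\mu$. Krengel [Kr] uses the first return map $T_A$ to a set $A$ of finite measure, and sets $h_{\rm Kr}(T)=\sup_A\mu(A)h(T_A)$. Roy [Ro] uses the entropy $h(T_*)$ of the Poisson suspension, a gas of indistinguishable particles each moved by $T$. The first quantity follows one particle and ignores the clock. The second keeps the clock and loses track of the particles.

Janvresse and de la Rue [JR] built a transformation with $0=h_{\rm Kr}(T)<h(T_*)$, and raised the question answered here:

> *Does $h_{\rm Kr}(T)\le h(T_*)$ hold for every conservative transformation?*

*Blocks.* Our formula for Poisson entropy resembles a result of Akhavi, Cesaratto, Paccaut, Rotondo and Vallée [ACPRV] on binary sources of zero entropy. They cut a word at its ones and pass to the block source $\mathcal B$, an induced system. For a class of intermittent maps, they prove that the information $\underline m(n)$ in a prefix and its mean number of blocks $\underline n(n)$ satisfy an extension of Abramov's formula,
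$$\underline m(n)\sim \mathcal E(\mathcal B)\,\underline n(n). \tag{1}$$
Our bridge between the two entropies is a product of similar form. Their transfer operator methods need a spectral gap, which is unavailable here, so the proofs are different.

*Scattered blocks.* When the words emitted by many particles are superposed, the recognizable parts of a word need not be intervals. We therefore allow a block to be any finite set of occurrences of nonzero symbols. Minimizing the product (frequency of blocks) × (entropy of the shape of a block) defines the *scattered block entropy*.

*Colourings.* To find the blocks, we give each particle a random bit, and measure the entropy of the resulting colouring given the uncoloured observation. If the observation consists of visible blocks which cannot be linked to each other, each block costs one bit. Our main task is a converse. Colourings are stable under sums and products in $\mathbb F_2$, and additive combinatorics turns this stability into actual blocks.

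*The four main results.* Theorem 6 describes colourings of a random partition. Theorem 7 computes the entropy of a sparse Poisson superposition of finite patterns. Theorem 8 identifies Poisson entropy with scattered block entropy. Theorem 9 bounds Krengel entropy by the same quantity and answers the question.

*Related works.* Parry [Pa] defined a third entropy and proved $h_{\rm Pa}\le h_{\rm Kr}$. Janvresse, Meyerovitch, Roy and de la Rue [JMRR] proved $h_{\rm Pa}(T)\le h(T_*)$. They also proved that the three entropies agree for rank-one transformations and for quasi-finite ones (those with a sweep-out set whose return time has finite entropy), and that Krengel and Poisson entropies agree relatively to a factor. Transformations which are not quasi-finite appear in [AP] and [JR]. To our knowledge, even the implication $h(T_*)=0\Rightarrow h_{\rm Kr}(T)=0$, singled out in [JR], was open.

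Colourings of random partitions are the divide-and-colour models of [ST]. Our one deep external tool is the theorem of Gowers, Green, Manners and Tao [GGMT].

*Plan of the paper.* Sections 2 and 3 define the dynamical objects and their finite models, and Section 4 states the results. Section 5 proves Theorem 6. Section 6 finds the blocks of a superposition, and Section 7 deduces Theorem 7. Sections 8 and 9 return to dynamics and prove Theorems 8 and 9.

## 2. Sources, entropies, scattered blocks

This section attaches three numbers $\mathcal K(\alpha)$, $\mathcal H(\alpha)$, $\mathcal S(\alpha)$ to a coding $\alpha$ of the system.

Logarithms are in base 2. We write $\eta(x)$ for the entropy of a Poisson variable $N$ of mean $x$. One has $\eta(x)=x\log(e/x)+\mathbb E\log N!$ and $\mathbb E\log N!\le\mathbb E\binom N2=x^2/2$. Also, $\eta(x)$ is at most the entropy of the geometric law of mean $x$. Hence
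$$x\log\tfrac1x\le\eta(x)\le x\log\tfrac1x+2x\quad(x\le1),\qquad \eta(x)\le3\sqrt x\quad(x\ge0). \tag{2}$$

### 2.1. Sources and Krengel entropy

Throughout, $T$ is an invertible, conservative, measure-preserving transformation of a standard $\sigma$-finite space $(\Omega,\mu)$. Ergodicity is not assumed.

A *coding* is a measurable map $\alpha:\Omega\to\Sigma\sqcup\{0\}$, with $\Sigma$ finite, such that $A=\{\alpha\ne0\}$ has finite positive measure. A point $x$ emits the word $(\alpha(T^tx))_{t\in\mathbb Z}$. For a finite word $w$ which is not identically zero, $p(w)$ is the measure of the set of points which emit $w$ from time 0.

Let $\varphi$ be the return time to $A$. Decomposing according to the last visit to $A$ before time $N$ gives
$$Q_N:=\sum_{|w|=N,\ w\neq 0^N}p(w)=\sum_{k<N}\mu(A\cap\{\varphi>k\})=o(N). \tag{3}$$

We set $\mathcal K(\alpha)=\mu(A)\,h(T_A,\alpha)$, where the entropy is taken for the normalized measure on $A$. Thus $h_{\rm Kr}(T)=\sup_\alpha\mathcal K(\alpha)$.

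### 2.2. Poisson entropy

Take a Poisson process of particles in $\Omega$ with intensity $\lambda\mu$. For $a\in\Sigma$, let $Y_t(a)$ be the number of particles which emit $a$ at time $t$. Let $h_\alpha(\lambda)$ be the entropy rate of $(Y_t)$.

Along a suitable increasing sequence of codings, the variables $Y_0$ generate the $\sigma$-algebra of the suspension. Hence $h(T_*)=\sup_\alpha h_\alpha(1)$. Superposition gives $h_\alpha(2\lambda)\le2h_\alpha(\lambda)$, so there is a nondecreasing limit
$$\mathcal H(\alpha)=\lim_{r\to\infty}2^r h_\alpha(2^{-r}).$$
The next lemma is a form of the linearity of Poisson entropy proved in [JMRR].

**Lemma 1.** *One has $h(T_*)=\sup_\alpha\mathcal H(\alpha)$.*

*Proof.* It suffices to prove $2^rh_\alpha(2^{-r})\le h(T_*)$. At intensity $\mu$, give the particles independent uniform labels in $\{1,\dots,2^r\}$. The counts sorted by label form a process $(\mathbf Y_t)$ of entropy rate $2^rh_\alpha(2^{-r})$.

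Given the unlabelled particles, $(\mathbf Y_t)_{0\le t<N}$ has entropy at most $rQ_N$. It therefore has entropy at most $rQ_N+1$ given some finite partition of the suspension. Cutting time into intervals of length $N$ bounds the rate by $h(T_*)+(rQ_N+1)/N$. Now use (3). ∎

### 2.3. Scattered blocks

A *pattern* is a finite nonempty subset of $\mathbb Z\times\Sigma$ whose points have distinct positions. Its *shape* is its class modulo translation. A nonzero finite word $w$ has the pattern $\{(t,w_t):w_t\ne0\}$.

**Definition 2** [Parsings]. A *parsing of depth $D$* assigns to each nonzero word $w$ of length $D$ a partition of its pattern into subsets, called *blocks*. The *frequency* of a shape $F$ is
$$\nu(F)=\frac1D\sum_{w}p(w)\,\#\{\text{blocks of }w\text{ with shape }F\}.$$
The frequency of blocks and the entropy of a block are
$$n_\nu=\sum_F\nu(F),\qquad \mathcal E_\nu=\sum_F\frac{\nu(F)}{n_\nu}\log\frac{n_\nu}{\nu(F)}.$$

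The parsing with one block per word has $n_\nu=Q_D/D$, which tends to 0 as $D\to\infty$.

**Definition 3** [Scattered block entropy].
$$\mathcal S(\alpha)=\lim_{\varepsilon\to0}\ \inf\{\,n_\nu\,\mathcal E_\nu:\ \text{parsings of any depth with }n_\nu\le\varepsilon\,\}.$$

*Stationary form of a parsing.* Give $x$ a uniform phase $\phi\in\mathbb Z/D\mathbb Z$. Cut its word into words of length $D$, starting at the times $t\equiv-\phi$, and parse each of them. For every $t$, the set of pairs $(x,\phi)$ for which a block of shape $F$ starts at time $t$ has measure $\nu(F)$.

## 3. Finite models: colourings and superpositions

This section introduces the finite setting of Sections 5–7.

### 3.1. Colourings and subalgebras

Let $\mathcal P$ be a random partition of a finite set $V$. A *colouring* $X\in\mathbb F_2^V$ gives each part an independent fair bit. We write $X^1,X^2,\dots$ for colourings of the same $\mathcal P$ which are independent given $\mathcal P$.

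A *subalgebra* of $\mathbb F_2^V$ is a subspace closed under pointwise products; it need not contain 1. It has a basis of indicators of disjoint sets, called its *atoms*.

The Ruzsa distance is $d[X;X']=H(X+X')-\frac12H(X)-\frac12H(X')$, computed for independent copies of $X$ and $X'$. For a subspace $U$, we write $d[X;U]$ for the distance to the uniform law on $U$. Then
$$d[X;U]=H(X\bmod U)+\tfrac12(\dim U-H(X)). \tag{4}$$
Since $H(X)\le H(X\bmod U)+\dim U$, this gives
$$H(X\bmod U)\le2d[X;U],\qquad|H(X)-\dim U|\le2d[X;U]. \tag{5}$$

### 3.2. Cyclic models

**Definition 4** [Models]. A *model* of depth $D$ is a nonnegative function $\sigma$ on the shapes which fit in $D$ consecutive positions, with mass $\|\sigma\|=\sum_F\sigma(F)|F|\le1$.

A *partial parsing* selects disjoint blocks in each shape. Counting these blocks with the weights $\sigma$ defines frequencies $\nu(F)$. The nonempty remainders, counted in the same way, form the *remainder model* $\sigma'$. A *parsing* leaves no remainder. We set
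$$\operatorname{cost}_r(\nu)=\sum_F\nu(F)\log\frac{2^r}{\nu(F)}.$$

The cost is nonnegative, nondecreasing in $r$, and subadditive in $\nu$.

We place the patterns on $G=\mathbb Z/2D\mathbb Z$. Each shape has $2D$ translates $\xi\subset G\times\Sigma$, and each translate has a well-defined first point. Elements of $G\times\Sigma$ are called *sites*.

At *level* $r\in\{0,1,\dots\}$, take independently a Poisson number, of mean $2^{-r}\sigma(\xi)$, of copies of each $\xi$. These copies are the *strings*. The *superposition* $Y$ records the number $Y(v)$ of strings through each site $v$.

Independently at each site, number the strings through it in uniformly random order. The strings then form a random partition $\mathcal P$ of
$$V=V(Y)=\{(v,i):1\le i\le Y(v)\}.$$
Let $X$ be a colouring of $\mathcal P$. With $\Lambda_r=2^{-r}|G|$, we have $\mathbb E|V|\le\Lambda_r$, and we define
$$E_\sigma(r)=\frac{H(Y)}{\Lambda_r},\qquad c_\sigma(r)=\frac{H(X\mid Y)}{\Lambda_r}.$$
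The index $\sigma$ is omitted when it is clear.

**Lemma 5** [Splitting]. *At level $r$, let $Y^0,Y^1$ be the superpositions of the strings of colour 0 and 1 under $X^1$.*

*(a) They are independent superpositions of level $r+1$. Given $(Y,X^1)$, the restrictions of $\mathcal P$ to the two colour classes are independent, with the conditional laws of level $r+1$ given $Y^0$ and $Y^1$.*

*(b) $H(X^{j+1}\mid Y,X^1,\dots,X^j)=\Lambda_r\,c(r+j)$. In particular, $c$ is nonincreasing.*

*(c) For $s\ge r$, one has $(s-r)c(s)-2^{-r}\le E(s)-E(r)\le(s-r)c(r)$.*

*(d) $r\,c(r)\le E(r)+1$ and $\|\sigma\|\le D\,c(r)$.*

*Proof.* The two colours give independent Poisson families. The numbering at a site consists of a uniform numbering within each colour and an independent uniform interleaving. The pair $(Y,X^1)$ records exactly $Y^0$, $Y^1$ and the interleavings. This proves (a), and (b) follows by iteration.

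The same description gives
$$H(X\mid Y)=H(Y^0)+H(Y^1)-H(Y)+\mathbb E\sum_v\log\binom{Y(v)}{Y^1(v)}.$$
The last term lies between 0 and $\sum_v\mathbb E\log Y(v)!\le2^{-r-1}\Lambda_r$. Hence $c(r)-2^{-r-1}\le E(r+1)-E(r)\le c(r)$. Summation gives (c) and the first part of (d).

Finally, $H(X\mid Y)\ge H(X\mid Y,\mathcal P)$. The right side is the mean number of strings, which is at least $\Lambda_r\|\sigma\|/D$. ∎

## 4. Statement of the four main results

### 4.1. The first main result: colourings

**Theorem 6.** *There is an absolute constant $C$ such that, for every random partition of a finite set $V$, some deterministic subalgebra $\mathcal A\subset\mathbb F_2^V$ satisfies*
$$d[X^1;\mathcal A]\le C\big(d[X^1;X^1]+I(X^1;X^2)\big).$$

### 4.2. The second main result: sparse superpositions

For any parsing of a model, $Y$ is determined by the numbers of blocks of each shape at each position. By (2), $E_\sigma(r)\le\operatorname{cost}_r(\nu)+2n_\nu$. The next theorem shows that the best parsing almost attains this bound, uniformly in $D$ and $\Sigma$.

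**Theorem 7.** *For every $B\ge1$ there are constants $r_B,C_B$ with the following property. If $r\ge r_B$ and a model $\sigma$ satisfies $E_\sigma(r)\le B$, then some parsing of $\sigma$ satisfies*
$$\operatorname{cost}_r(\nu)\le E_\sigma(r)+C_B\,r^{-1/10}.$$

### 4.3. The third main result: an Abramov formula for Poisson entropy

**Theorem 8.** *Every coding satisfies $\mathcal H(\alpha)=\mathcal S(\alpha)$. Consequently, $h(T_*)=\sup_\alpha\mathcal S(\alpha)$.*

### 4.4. The fourth main result: comparison of the entropies

**Theorem 9.** *Every coding satisfies $\mathcal K(\alpha)\le\mathcal S(\alpha)$. Consequently, every conservative measure-preserving automorphism of a standard $\sigma$-finite space satisfies*
$$h_{\rm Kr}(T)\le h(T_*).$$

## 5. Sums and products. Proof of the first main result

We first approximate the colouring by a subspace, and then replace the subspace by a subalgebra.

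### 5.1. Two results from additive combinatorics

**Theorem 10** ([GGMT], Theorem 1.8 and Lemma A.2; part (b) goes back to [Ta]). *Let $X,X'$ be jointly distributed in $\mathbb F_2^V$.*

*(a) Some subspace $U$ satisfies $d[X;U]\le6\,d[X;X]$.*

*(b) With $Z=X+X'$,*
$$\sum_z\mathbb P(Z=z)\,d\big[(X\mid Z=z);(X'\mid Z=z)\big]\le3I(X;X')+2H(Z)-H(X)-H(X').$$

### 5.2. Two lemmas of linear algebra

The first lemma is the known comparison of slice rank and analytic rank [AKZ, CM]. We include a proof, which follows Lampert [La] and Haramaty and Shpilka [HS].

**Lemma 11.** *Let $\beta:U\times U\to L$ be a bilinear map of finite $\mathbb F_2$-spaces with at least $2^{-k}|U|^2$ zeros. Then $\beta(U',U')\subset L'$ for some subspaces with $\operatorname{codim}U'\le10k$ and $\dim L'\le8k$.*

*Proof.* Let $(u,v)$ be a uniformly random zero. Then
$$\mathbb E\operatorname{rk}\beta(u,\cdot)=\dim U-H(v\mid u)\le k,$$
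and likewise $\mathbb E\operatorname{rk}\beta(\cdot,v)\le k$. Choose $v_0$ with
$$\operatorname{rk}\beta(\cdot,v_0)+\mathbb E[\operatorname{rk}\beta(u,\cdot)\mid v=v_0]\le2k.$$
The space $U_1=\ker\beta(\cdot,v_0)$ has codimension at most $2k$, and the mean rank of $\beta(u,\cdot)$ over $u\in U_1$ is at most $2k$. Writing $u=u'+(u+u')$ and averaging over $u'\in U_1$ shows that all these ranks are at most $4k$.

Now consider any linear space of maps with maximal rank $\rho$, attained by $M_0$. We claim that all its maps send a common subspace of codimension at most $2\rho$ into a common subspace of dimension at most $2\rho$.

Choose bases with $M_0=\operatorname{diag}(I_\rho,0)$. Let $M$ be in the space, and let $j$ be the rank of its lower right block. Take Schur complements with respect to an invertible $j\times j$ submatrix of that block. For some $\rho\times\rho$ matrix $N$, we get
$$\rho\ge\operatorname{rk}M\ge j+\operatorname{rk}N,\qquad\rho\ge\operatorname{rk}(M+M_0)\ge j+\operatorname{rk}(N+I_\rho).$$
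Adding gives $j\le\rho/2$. The claim follows by induction, applied to the induced maps $\ker M_0\to\operatorname{coker}M_0$.

Apply the claim to the maps $\beta(u,\cdot)$, $u\in U_1$, and intersect the resulting subspace with $U_1$. ∎

The second lemma is an elementary relative of Kneser's theorem for codes [MZ].

**Lemma 12.** *Let $U'\subset U''\subset\mathbb F_2^V$ be subspaces such that $U''$ contains all products of two elements of $U'$. Put $k'=\dim U''-\dim U'$. Then some subalgebra $\mathcal A$ with $\dim\mathcal A\le\dim U'$ contains a subspace $U_0\subset U'$ of codimension at most $k'$.*

*Proof.* Choose $J\subset V$ such that restriction $U'\to\mathbb F_2^J$ is bijective, and let $(u_j)_{j\in J}$ be the corresponding basis of $U'$. Add a set $J'$ of $k'$ points such that restriction to $J\cup J'$ is injective on $U''$. Let $U_0$ consist of the elements of $U'$ which vanish on $J'$.

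If $u\in U_0$ and $u(j)=0$, the product $uu_j\in U''$ vanishes on $J\cup J'$, so it is zero. Therefore, if $u_j(p)=1$, evaluation at $p$ vanishes on the kernel of evaluation at $j$ in $U_0$. As a linear form on $U_0$, it is either zero or evaluation at $j$. If $u_j(p)=0$ for all $j$, it is zero.

So the points of $V$ induce at most $|J|$ nonzero forms on $U_0$. Take as atoms the sets of points which induce the same nonzero form. ∎

### 5.3. Proof of Theorem 6

Write $X=X^1$ and $\kappa=d[X;X]+I(X^1;X^2)$. By Theorem 10(a) and (5), there is a subspace $U$, with quotient map $\pi$, such that
$$H(\pi X)\le12\kappa,\qquad|H(X)-\dim U|\le12\kappa.$$
The vector $X^1X^2+X^3$ is again a colouring. Hence $H(\pi(X^1X^2))\le2H(\pi X)\le24\kappa$, and
$$H\big(X^1,X^2\mid\pi X^1,\pi X^2,\pi(X^1X^2)\big)\ge2\dim U-73\kappa.$$
Put $k=73\kappa$. For some $x_1,x_2,z$, the equation $\pi((x_1+u)(x_2+v))=z$ thus has at least $2^{-k}|U|^2$ solutions $(u,v)\in U^2$.

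An affine equation has no more solutions than its homogeneous part. Apply this first in $v$ and then in $u$. It follows that $\beta(u,v)=\pi(uv)$ has at least $2^{-k}|U|^2$ zeros.

Apply Lemma 11, and then Lemma 12 with $U''=\pi^{-1}(L')$, for which $k'\le18k$. We obtain a subalgebra $\mathcal A$ with $\dim\mathcal A\le\dim U$ which contains a subspace of $U$ of codimension at most $28k$. By (4),
$$d[X;\mathcal A]\le12\kappa+28k+6\kappa.\qquad∎$$

## 6. The blocks of a superposition

This section treats a level $s\ge1$ at which $c$ decreases slowly:
$$c(s-1)-c(s-1+j)\le\kappa j\qquad\text{for all }j\ge0. \tag{6}$$
We show that the superposition then contains canonical blocks, and that these blocks are almost independent. We write $\Lambda=\Lambda_s$. Implied constants are absolute unless an index is shown.

### 6.1. The algebra of a superposition

At a given level, let $X_y$ be the colouring conditioned on $Y=y$. Given $Y=y$, choose $\mathcal A$ uniformly, with fresh randomness, among the subalgebras which minimize $d[X_y;\mathcal A]$.

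**Lemma 13.** *Under (6), at each level $i\in\{s,s+1\}$,*
$$H(X\bmod\mathcal A\mid Y,\mathcal A)=O(\kappa\Lambda_i),\qquad\mathbb E\dim\mathcal A=\Lambda_i\big(c(s)+O(\kappa)\big).$$

*Proof.* At level $i$, Lemma 5(b) gives
$$I(X^1;X^2\mid Y)=\Lambda_i(c(i)-c(i+1))=O(\kappa\Lambda_i).$$

Next work at level $i-1$, and apply Theorem 10(b) to $X^1,X^2$ given $Y$. Their sum $Z$ is a colouring, so the three entropies on the right cancel. Given $Z$, the vector $X^2$ is a translate of $X^1$.

The pair $(Z,X^1)$ is itself a pair of colourings which are independent given $\mathcal P$. By Lemma 5(a), the law of $X^1$ given $(Y,Z)$ is a product of two conditional laws of level $i$. Ruzsa distance is additive over products, so at level $i$ we obtain
$$2\,\mathbb E\,d[X_Y;X_Y]\le3\Lambda_{i-1}\big(c(i-1)-c(i)\big)=O(\kappa\Lambda_i).$$
Theorem 6 gives $\mathbb E\,d[X_Y;\mathcal A]=O(\kappa\Lambda_i)$, and (5) concludes. ∎

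### 6.2. The atoms are canonical

The atoms of $\mathcal A$ are defined from the whole superposition. We now show that most of them depend only on the string which contains them. A subset of a string is viewed as a subset of $V$.

**Proposition 14** [Canonical blocks]. *Under (6), there is a partial parsing $\Phi$ of $\sigma$ with the following property at level $s$. The set of atoms of $\mathcal A$ and the set of $\Phi$-blocks of the strings have a symmetric difference of mean size $O(\kappa\Lambda)$. In particular, the total frequency of $\Phi$-blocks is $c(s)+O(\kappa)$.*

*Proof.* *Step 1: removing half of the strings.* Split the strings according to $X^1$. Choose independently the algebras of level $s+1$ for $Y^0$ and $Y^1$, and let $\mathcal A'\subset\mathbb F_2^V$ be their direct sum.

Condition on $(Y,X^1,\mathcal A,\mathcal A')$. Then $X^2$ has conditional entropy $\Lambda c(s+1)$. By Lemmas 5(a) and 13, its classes modulo $\mathcal A$ and modulo $\mathcal A'$ have conditional entropy $O(\kappa\Lambda)$. Together they determine its class modulo $\mathcal C=\mathcal A\cap\mathcal A'$. Hence
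$$\mathbb E\dim\mathcal C\ge\Lambda(c(s)-O(\kappa)).$$
The codimensions $j,j'$ of $\mathcal C$ in $\mathcal A,\mathcal A'$ therefore have mean $O(\kappa\Lambda)$.

An atom of $\mathcal C$ is a union of atoms of $\mathcal A$, and at most $j$ of these unions have more than one term. The same holds for $\mathcal A'$. So the sets of atoms of $\mathcal A$ and $\mathcal A'$ differ in at most $3(j+j')$ elements.

An atom of $\mathcal A$ which meets two strings receives both colours under $X^1$ with conditional probability at least $1/2$. It is then not an atom of $\mathcal A'$. Hence the mean number of atoms of $\mathcal A$ which meet two strings is $O(\kappa\Lambda)$.

*Step 2: resampling the other strings.* Let $F$ be a nonempty set of sites in the support of $y$, and lift it to $V(y)$ by choosing one index at each site. Let $f_i(y,F)$ be the probability, at level $i$ and given $Y=y$, that this lift is an atom.

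The law of $X_y$ is invariant under renumbering at each site, so $f_i$ does not depend on the lift. It is also invariant under simultaneous translation of $y$ and $F$. If $F\ne F'$ intersect, then $f_i(y,F)+f_i(y,F')\le1$.

Put $\delta(a,b)=a(1-b)+b(1-a)$. This is the probability that independent bits of means $a$ and $b$ differ, so $\delta$ satisfies the triangle inequality. For $\emptyset\ne F\subset\xi$ with $\sigma(\xi)>0$, define
$$u(\xi,F)=\mathbb E f_{s+1}(1_\xi+Y^0,F),$$
$$\delta_{\xi,F}=\mathbb E\,\delta\big(f_s(1_\xi+Y^0+Y^1,F),\,f_{s+1}(1_\xi+Y^0,F)\big).$$

We use the Mecke identity $\mathbb E[N\psi(N)]=x\,\mathbb E\psi(N+1)$ for a Poisson variable $N$ of mean $x$. It shows that
$$\sum_{\xi,F}2^{-s}\sigma(\xi)\,\delta_{\xi,F}$$
is the mean number of subsets of strings which are atoms of exactly one of $\mathcal A,\mathcal A'$. By Step 1, this sum is $O(\kappa\Lambda)$.

Since $Y^0$ and $Y^1$ are independent with the same law, the triangle inequality gives
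$$2u(1-u)=\mathbb E\,\delta\big(f_{s+1}(1_\xi+Y^0,F),f_{s+1}(1_\xi+Y^1,F)\big)\le2\delta_{\xi,F}.$$
Set $\Phi(\xi)=\{F:u(\xi,F)>1/2\}$. These sets are disjoint, and the rule commutes with translations, so it is a partial parsing. Moreover,
$$\mathbb E\,\delta\big(1_{F\in\Phi(\xi)},f_s(1_\xi+Y^0+Y^1,F)\big)\le\min(u,1-u)+\delta_{\xi,F}\le3\delta_{\xi,F}.$$
Summing with the Mecke identity bounds the mean number of discrepancies inside strings by $O(\kappa\Lambda)$. Step 1 bounds the others. ∎

### 6.3. Canonical blocks are almost independent

**Proposition 15** [Entropy of the blocks]. *Let $m\ge2$ and $K\ge1$. Assume (6) with $\kappa=m^{-1.9}$, and assume $c(s)\le1/m$ and $s\le Km$.*

*Let $\mathcal F$ be a set of shapes with at most $10m$ points each, divided into at most $2^{Km}$ types. Select the $\Phi$-blocks whose shape lies in $\mathcal F$. Let $\nu(\tau)$ be the frequency of selected blocks of type $\tau$, and let $\sigma'$ be the remainder model. Then*
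$$E_\sigma(s)\ge E_{\sigma'}(s)+\sum_\tau\nu(\tau)\log\frac{2^s}{\nu(\tau)}-O_K(m^{-0.4}\log m).$$

*Proof.* Let $V_R\subset V$ be the complement of the selected blocks, and let $V_Z$ be the set of their first points. Let $R$ be the superposition of the remainders, so that $H(R)=\Lambda E_{\sigma'}(s)$.

Let $Z(g,\tau)$ count the selected blocks of type $\tau$ which start at position $g$. A string contributes at most one such block, so $Z(g,\tau)$ is Poisson of mean $2^{-s}\nu(\tau)$.

*Step 1: recovering the blocks from $Y$.* Call a selected block *missed* if it is not an atom of $\mathcal A$. The mean number of missed blocks is $O(\kappa\Lambda)$. Let $W$ record:

- which atoms are selected blocks;
- the union $S$ of the missed blocks;
- the first points and the types of the missed blocks.

Then $(Y,\mathcal A,W)$ determines $V_R$, $V_Z$, $R$ and $Z$.

The first item costs at most $\mathbb E\dim\mathcal A=O(\Lambda/m)$ bits. For the second, compare with the law which gives $S$ the probability $m^{-|S|}(1+1/m)^{-|V|}$. The cost is at most $\mathbb E|S|\log m+2\Lambda/m$, where $\mathbb E|S|=O(m\kappa\Lambda)$. The third item costs at most $\mathbb E|S|+O(Km\kappa\Lambda)$.

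Since $\mathcal A$ is independent of the strings given $Y$, we obtain
$$H(R,Z\mid Y)\le H(W\mid Y,\mathcal A)=O_K(\Lambda m^{-0.9}\log m). \tag{7}$$

*Step 2: the colours of the blocks are almost uniform.* Let $t=\lceil\sqrt m\rceil$. By Lemma 5(b) and (6),
$$H(X^1,\dots,X^t\mid Y,\mathcal A)\ge t\Lambda(c(s)-\kappa t).$$
Conditioning on $W$ removes at most $H(W\mid Y,\mathcal A)$ bits. Subadditivity and (7) then give
$$H(X\mid Y,\mathcal A,W)\ge\Lambda c(s)-O_K(\Lambda m^{-1.4}\log m). \tag{8}$$

For an upper bound, reveal $X\bmod\mathcal A$ and the value of $X$ at one point of each atom which is not a selected block. These data determine $X$ on $V_R$. Together with $X|_{V_Z}$, they determine all of $X$. By Lemma 13 and Proposition 14, they cost at most $\Lambda c(s)-\mathbb E|V_Z|+O(\kappa\Lambda)$ bits. Comparison with (8) yields
$$\mathbb E|V_Z|-H\big(X|_{V_Z}\bigm|Y,\mathcal A,W,X|_{V_R}\big)=O_K(\Lambda m^{-1.4}\log m). \tag{9}$$

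The colouring splits $(R,Z)$ into independent pairs $(R^0,Z^0)$ and $(R^1,Z^1)$ of level $s+1$. With $\mathrm{KL}$ denoting relative entropy, define
$$\theta=\mathbb E\ \mathrm{KL}\Big(\operatorname{law}(Z^1\mid Z,R^0,R^1)\ \Big\|\ \bigotimes_{g,\tau}\operatorname{Bin}\big(Z(g,\tau),\tfrac12\big)\Big).$$
The left side of (9) is a mean relative entropy with respect to the uniform law. Its conditioning determines $(Z,R^0,R^1)$. By data processing and convexity,
$$\theta=O_K(\Lambda m^{-1.4}\log m). \tag{10}$$

*Step 3: from two copies to many.* Put
$$\Delta=\sum_{g,\tau}H(Z(g,\tau))-H(Z\mid R).$$
This is the relative entropy of $(R,Z)$ with respect to the law in which $R$ and all the $Z(g,\tau)$ are independent, with unchanged marginals. Let $\Delta'$ be the same quantity for $(R^0,Z^0)$. Data processing gives $\Delta\le2\Delta'$.

Take independent copies $(R_b,Z_b)$ of $(R^0,Z^0)$, indexed by $b\in\{0,1\}^q$. Put $\mathbf R=(R_b)_b$ and $\bar Z=\sum_bZ_b$. At each $(g,\tau)$, number the blocks counted by $\bar Z$ in uniformly random order. Let $\mathbf b_j$ list, for all these blocks, the $j$-th bit of the index of their copy.

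Under the independent reference law, all these bits are uniform and independent given $(\bar Z,\mathbf R)$. Writing $|\bar Z|$ for the total number of blocks, the chain rule for relative entropy gives
$$2^q\Delta'=\Big[\sum_{g,\tau}H(\bar Z(g,\tau))-H(\bar Z\mid\mathbf R)\Big]+\Big[q\,\mathbb E|\bar Z|-H(\mathbf b_1,\dots,\mathbf b_q\mid\bar Z,\mathbf R)\Big].$$
The second bracket is at most
$$\sum_{j=1}^q\Big(\mathbb E|\bar Z|-H\big(\mathbf b_j\mid(\mathbf b_i)_{i\ne j},\bar Z,\mathbf R\big)\Big).$$
In the $j$-th term, the copies form $2^{q-1}$ independent pairs. The conditioning reveals the sum within each pair, the remainders, and an independent interleaving of the pairs. This term therefore equals $2^{q-1}\theta$.

We bound the first bracket with $\eta(x)\le3\sqrt x$ and $\sum_\tau\sqrt{\nu(\tau)}\le2^{Km/2}$. This gives
$$\Delta\le q\theta+6\Lambda\,2^{(Km+s-q)/2}.$$
Take $q=\lceil2Km+2\log m\rceil$. By (10), $\Delta=O_K(\Lambda m^{-0.4}\log m)$. Finally,
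$$H(Y)\ge H(R)+\sum_{g,\tau}H(Z(g,\tau))-\Delta-H(R,Z\mid Y),$$
and the result follows from (2) and (7). ∎

## 7. Proof of the second main result

We remove blocks in stages. Each stage reduces the bound on $c$ by a fixed factor, and the errors form a geometric series.

### 7.1. One stage

**Proposition 16** [Extraction]. *Let $B\ge1$, and let $m$ be large enough in terms of $B$. Suppose $E_\sigma(r)\le B$ and $c_\sigma(r)\le1/m$. Then there are a level $s\ge r$ and a partial parsing, with frequencies $\nu$ and remainder $\sigma'$, such that*
$$\operatorname{cost}_s(\nu)+E_{\sigma'}(s)\le E_\sigma(r)+O_B(m^{-0.1}),\qquad c_{\sigma'}(s)\le0.9/m.$$

*Proof.* *Choice of the level.* Put $\kappa=m^{-1.9}$ and $t=\lceil m^{0.9}\rceil$. Let $s-1$ minimize $c(i)+\kappa i$ over the integers $i\ge r+2t$. Then (6) holds. Also $\kappa(s-1-r-2t)\le1/m$, so $s\le r+3t+1$. By Lemma 5(c),
$$E_\sigma(s)\le E_\sigma(r)+O(m^{-0.1})\le B+1. \tag{11}$$

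If $c(s)\le1/(2m)$, the empty partial parsing works. Assume from now on that $c(s)>1/(2m)$. Lemma 5(d) gives $s\le2(B+2)m$, so Proposition 15 applies with $K=10(B+2)+2$.

*Choice of the blocks.* By Proposition 14, the total frequency of $\Phi$-blocks lies between $0.4/m$ and $2/m$. Since $\|\sigma\|\le1$, the blocks with more than $10m$ points have total frequency at most $0.1/m$.

Put $\ell=10(B+2)m+1$. A shape with at most $10m$ points is *rare* if its frequency among $\Phi$-blocks is less than $2^{-\ell}$, and *common* otherwise.

Group the rare shapes into types of frequency less than $2^{1-\ell}$, all but one of frequency at least $2^{-\ell}$. There are at most $2^\ell+1$ types. By Proposition 15 and (11), their total frequency is at most $(B+2)/(\ell-1)=0.1/m$.

Our partial parsing selects the $\Phi$-blocks of common shape. Thus $0.2/m\le n_\nu\le2/m$. There are at most $2^\ell$ common shapes. Applying Proposition 15 with one type for each of them gives
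$$E_\sigma(s)\ge E_{\sigma'}(s)+\operatorname{cost}_s(\nu)-O_B(m^{-0.4}\log m). \tag{12}$$
With (11), this proves the first assertion.

*Decrease of $c$.* At level $s-t$, the superposition is determined by that of the remainders and by the numbers of selected blocks of each shape at each position. By (2),
$$E_\sigma(s-t)\le E_{\sigma'}(s-t)+\operatorname{cost}_s(\nu)-tn_\nu+2n_\nu.$$
Subtract this from (12), and use $E_\sigma(s)-E_\sigma(s-t)\le t/m$. We obtain
$$E_{\sigma'}(s)-E_{\sigma'}(s-t)\le0.8\,t/m+O_B(m^{-0.4}\log m).$$
By Lemma 5(c), the left side is at least $t\,c_{\sigma'}(s)-2^{-t}$. Since $t/m\ge m^{-0.1}$, the second assertion follows for large $m$. ∎

### 7.2. End of the proof of Theorem 7

Put $\sigma_0=\sigma$, $r_0=r$ and $m_j=(10/9)^jr/(B+1)$. By Lemma 5(d), $c_{\sigma_0}(r_0)\le1/m_0$.

Apply Proposition 16 repeatedly, with $B+1$ in place of $B$. We obtain nondecreasing levels $r_j$, frequencies $\nu_j$ and remainders $\sigma_j$ such that $c_{\sigma_j}(r_j)\le1/m_j$ and
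$$E_{\sigma_j}(r_j)+\sum_{i=1}^j\operatorname{cost}_{r_i}(\nu_i)\le E_\sigma(r)+O_B\Big(\sum_{i<j}m_i^{-0.1}\Big)=E_\sigma(r)+O_B(r^{-0.1}).$$
For $r$ large, the right side is at most $B+1$, so the iteration can continue indefinitely.

By Lemma 5(d), $\|\sigma_j\|\le D/m_j\to0$. For $j$ large, the parsing of $\sigma_j$ into single points therefore has $\operatorname{cost}_r$ at most $r^{-0.1}$. Together with the $j$ partial parsings, it gives a parsing of $\sigma$. Subadditivity and monotonicity of the cost give the required bound. ∎

## 8. Proof of the third main result

By Lemma 1, it suffices to prove $\mathcal H(\alpha)=\mathcal S(\alpha)$. Dividing $\mu$ by a power of 2 divides both sides by that power. We may thus assume $\mu(A)\le1$.

### 8.1. The upper bound on $\mathcal H(\alpha)$

Fix a parsing and $\lambda\le1$. Give each particle an independent phase, and parse its word in the stationary form of Section 2.3. The number of blocks of shape $F$ which start at time $t$ is Poisson of mean $\lambda\nu(F)$. These numbers, for $-D<t<N$, determine $Y_0,\dots,Y_{N-1}$. By (2),
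$$\frac{h_\alpha(\lambda)}\lambda\le\frac1\lambda\sum_F\eta(\lambda\nu(F))\le n_\nu\mathcal E_\nu+n_\nu\log\frac4{\lambda n_\nu}.$$
Let $n_\nu\to0$ along parsings which realize $\mathcal S(\alpha)$, and then let $\lambda\to0$. We obtain $\mathcal H(\alpha)\le\mathcal S(\alpha)$.

### 8.2. The lower bound on $\mathcal H(\alpha)$

Assume $\mathcal H(\alpha)<\infty$. Define a model of mass $\mu(A)$ by
$$\sigma_D(F)=\frac1D\sum\{p(w):\ |w|=D,\ w\text{ has shape }F\}.$$
A parsing of $\sigma_D$ gives a parsing of depth $D$ of the source, with the same frequencies.

At level $r$, with $\lambda=2^{-r}$, the superposition can be generated as follows. At each position of $G$, start a Poisson number of copies of each nonzero word $w$ of length $D$, with mean $\lambda p(w)/D$.

Let $N$ divide $D$, and consider an arc of $N$ positions. The words which cover the whole arc produce the law of $(Y_0,\dots,Y_{N-1})$ at intensity $\lambda(D-N+1)/D$. Its entropy is at most the entropy at intensity $\lambda$, because adding an independent summand cannot decrease entropy. The other words contribute, at each site of the arc, a Poisson variable of mean at most $N/D$.

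Cutting $G$ into such arcs gives, with $(Y_t)$ taken at intensity $\lambda$,
$$\lambda E_{\sigma_D}(r)\le\frac1NH(Y_0,\dots,Y_{N-1})+3|\Sigma|\sqrt{N/D}.$$
Choose $N$ and then $D$ so large that $E_{\sigma_D}(r)\le\mathcal H(\alpha)+1/r$. For $r$ large, Theorem 7 with $B=\mathcal H(\alpha)+1$ gives a parsing with
$$n_\nu\mathcal E_\nu+r\,n_\nu\le\operatorname{cost}_r(\nu)\le\mathcal H(\alpha)+O_B(r^{-1/10}).$$
As $r\to\infty$, this forces $n_\nu\to0$ and gives $\mathcal S(\alpha)\le\mathcal H(\alpha)$. ∎

## 9. Return to Krengel entropy

The induced process reads the nonzero symbols in chronological order. To recover it from the blocks, we must describe how they interleave, although the gaps between them may have infinite entropy. We count interleavings as regions of a hyperplane arrangement, in the manner used for order types in [GP].

### 9.1. Proof of the fourth main result

**Proposition 17** [Cost of interleaving]. *Every parsing satisfies*
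$$\mathcal K(\alpha)\le n_\nu\mathcal E_\nu+2n_\nu\log\frac{e\,\mu(A)}{n_\nu}.$$

*Proof.* Choose $x$ according to the normalized measure on $A$, with an independent uniform phase $\phi$, and parse its word. The map $(x,\phi)\mapsto(T_Ax,\phi+\varphi(x))$ preserves this probability. Hence each visit to $A$ starts a block of shape $F$ with probability $\nu(F)/\mu(A)$.

Let $\mathbf a$ be the word of the first $M$ nonzero symbols from time 0. Let $k$ be the number of blocks which start at these $M$ visits, so that $\mathbb Ek=Mn_\nu/\mu(A)$. These blocks contain at most $M'=M+D$ points. Let $\mathbf a'$ be the word formed by their symbols in chronological order.

A visit among the first $M$ which lies outside these blocks is one of the first $D$ visits. Thus $\mathbf a$ is determined by $\mathbf a'$ and a bounded amount of extra information, and
$$H(\mathbf a)\le H(\mathbf a'\mid k)+O_{D,\Sigma}(\log M).$$

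List the $k$ blocks in an independent, uniformly random order. Let $F_1,\dots,F_k$ be their shapes and $t_1,\dots,t_k$ their starting times. Comparison with the product law $(\nu/n_\nu)^{\otimes k}$ gives
$$H(F_1,\dots,F_k\mid k)\le\mathbb E\sum_{i\le k}\log\frac{n_\nu}{\nu(F_i)}=\frac M{\mu(A)}\,n_\nu\mathcal E_\nu.$$

Given the list of shapes, consider in $\mathbb R^k$ the hyperplanes $t_i+f=t_j+f'$. Here $i<j$, and $f,f'$ are positions in $F_i,F_j$, measured from their first points. There are at most $M'^2$ hyperplanes, and the vector of starting times lies on none of them. For $k\ge1$, the number of regions is at most
$$\sum_{i\le k}\binom{M'^2}i\le\Big(\frac{eM'^2}k\Big)^k.$$

The list and the region determine the relative order of all the points. They therefore determine both $\mathbf a'$ and the random permutation used to list the blocks. Given $k$, this permutation is uniform and independent of $\mathbf a'$. Hence
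$$H(\mathbf a'\mid k)+\mathbb E\log k!\le\frac M{\mu(A)}\,n_\nu\mathcal E_\nu+\mathbb E\Big[k\log\frac{eM'^2}k\Big].$$
Using $k!\ge(k/e)^k$ and Jensen's inequality,
$$H(\mathbf a'\mid k)\le\frac M{\mu(A)}\,n_\nu\mathcal E_\nu+2\,\mathbb Ek\,\log\frac{eM'}{\mathbb Ek}.$$
Multiply by $\mu(A)/M$ and let $M\to\infty$. ∎

Letting $n_\nu\to0$ in Proposition 17 gives $\mathcal K(\alpha)\le\mathcal S(\alpha)$. Taking the supremum over $\alpha$ and using Theorem 8 gives $h_{\rm Kr}(T)\le h(T_*)$. This proves Theorem 9. ∎

### 9.2. Application to the spectrum

In finite measure, singular spectrum classically implies zero entropy. The corresponding fact for Poisson entropy is contained in [JMRR], and it now passes to Krengel entropy.

**Corollary 18.** *If the Koopman operator of $T$ has singular spectrum, then $h(T_A)=0$ for every set $A$ of finite positive measure.*

*Proof.* For any coding and any $a\in\Sigma$, the process $Y_t(a)$ at intensity $\mu$ has covariances $\mu(\{\alpha=a\}\cap T^{-t}\{\alpha=a\})$. Its spectral measure is singular. By the Kolmogorov–Szegő theorem, it is determined by its past. Hence $h_\alpha(1)=0$ for every $\alpha$, so $h(T_*)=0$, and Theorem 9 applies. ∎

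### 9.3. Remarks on the final result

(a) With Parry's inequality, the three entropies are always ordered:
$$h_{\rm Pa}(T)\le h_{\rm Kr}(T)\le h(T_*).$$
This contains the inequality $h_{\rm Pa}(T)\le h(T_*)$ of [JMRR]. By the example of [JR], the second inequality can be strict.

(b) The proof explains the direction of the inequality. Poisson entropy pays for the shapes of the blocks, including their internal gaps. Krengel entropy needs only their symbols and their interleaving. By Proposition 17, the interleaving costs, per block, only a logarithm of the mean block size.
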